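\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\renewcommand{\d}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Body-attitude alignment with local interactions: link with plane rotators, and long-range order without reflection positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rigid bodies, described by rotation matrices, which align with their neighbours in the presence of rotational noise. We prove that in three dimensions, at low noise, the equilibrium state has long-range order: the attitudes of two bodies are close, whatever their distance and the size of the system. The same holds for rodlike molecules with Maier--Saupe interaction and for the classical $O(n)$ models.

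The result requires no reflection positivity and no translation invariance. On the cubic lattice it holds for arbitrary nonnegative couplings which are at least $\beta$ between nearest neighbours, with mean square misalignment $O(1/\beta)$. It also holds on every supercritical percolation cluster of $\Z^3$, and for a continuum fluid of hard spheres carrying attitudes.

The proof starts from the observation that, once one entry of each matrix is fixed, the remaining Euler angles form a ferromagnetic system of plane rotators. An induction on scales shows that the random couplings of this system are large on a well connected set.
\end{abstract}

\section*{Introduction}

The alignment of rigid bodies is well understood when every body interacts with all the others. Frouvelle~\cite{F} showed that the mean-field Fokker--Planck equation has exponentially stable ordered states beyond a first order transition. His work uses the classification of equilibria of~\cite{DDFM}, and a link through quaternions with the Maier--Saupe theory of rodlike polymers. This all-to-all system is a simplification of models in which a body only sees its neighbours~\cite{DFM}. Can such local interactions align an arbitrarily large group against the noise? The mean-field limit does not decide this question. In the plane, the Mermin--Wagner theorem forbids such order at equilibrium.

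In dimension three, this is the problem of the breaking of a continuous symmetry. For plane rotators the symmetry group is abelian, and flexible methods are available~\cite{FS,KK,GS}. Combined with Ginibre's inequality~\cite{G}, they cover general ferromagnetic couplings and supercritical percolation clusters~\cite{DG}. Much less is known for non-abelian groups. The infrared bounds of Fr\"ohlich, Simon and Spencer~\cite{FSS} apply to nematic models as well~\cite{AZ,BC}, but need reflection positivity, which can be lost by changing a single coupling. Balaban's renormalization group~\cite{B1,B2} treats translation invariant $O(n)$ models on the lattice. Garban and Spencer~\cite{GS} treat general groups, but only with a special quenched disorder (the Nishimori line). For liquid crystals, the results outside the reflection positive class concern finitely many orientations~\cite{DiG,He} or the limit of infinite range~\cite{EG}.

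The purpose of this paper is to give a short proof of long-range order which applies to body attitudes, to rods and to unit vectors, and which only uses a lower bound on the couplings. For attitudes $A_x\in SO_3(\R)$ in a cube of $\Z^3$, with any couplings $J_{xy}\geqslant0$ which are at least $\beta$ between nearest neighbours, we obtain
\[
\E\,\|A_x-A_y\|^2\leqslant C/\beta\qquad\text{for all }x,y,
\]
with a universal constant $C$. We also obtain long-range order on supercritical percolation clusters and in a continuum fluid. To our knowledge, all three statements are new even for the classical Heisenberg model.

Conditioning a spin model to get plane rotators is an old idea~\cite{Du}. It has been discussed in dimension two in connection with the conjectured mass gap~\cite{PS,AGS}. The difficulty is that the conditional couplings vanish where the spins are close to a pole, so that some order is needed before any can be proved. We break this circle by an induction on scales. Order at one scale keeps the spins away from suitable poles at the next scale, and the plane rotator estimates then restore the accuracy that was lost. We borrow the inequality of Messager, Miracle-Sol\'e and Pfister~\cite{MMP}, and the random path argument of Garban and Spencer~\cite{GS}, which builds on~\cite{AMMSS,BPP}. The counting of binary trees is a standard device in dependent percolation, see~\cite{Sz}.

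In Section~\ref{sec-model} we describe the model and the networks that we allow. Section~\ref{sec-link} gives the link with plane rotators, and Section~\ref{sec-rotators} the inequalities that we need for them. In Section~\ref{sec-paths} we construct many almost disjoint families of random paths in a cube with holes at all scales. Section~\ref{sec-scales} contains the induction. In Section~\ref{sec-order} we prove the main result, Theorem~\ref{thm-main}, deduce the three applications in Theorem~\ref{thm-appl}, and discuss what remains open.

\section{A system of rigid bodies on a network}\label{sec-model}

\subsection{The model and its invariant measure}

As in~\cite{F}, matrices are given the scalar product $A\cdot A'=\frac12\mathrm{Tr}(AA'^\top)$. Let $V$ be a finite set of bodies, with symmetric alignment rates $\nu_{xy}\geqslant0$ and noise intensity $\tau$. Their attitudes follow
\[
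\d A_x=\sum_{y}\nu_{xy}P_{T_{A_x}}A_y\,\d t+2\sqrt\tau\,P_{T_{A_x}}\circ\d B_{t,x},
\]
where $P_{T_A}$ is the projection on the tangent space of $SO_3(\R)$ at $A$. This is an elliptic gradient diffusion on a compact connected manifold. With $J_{xy}=\nu_{xy}/\tau$ and $s_x=A_x$, its law converges to the Gibbs measure
\begin{equation}\label{gibbs}
\frac1Z\exp\Big(\sum_{\{x,y\}}J_{xy}\,s_x\cdot s_y\Big)\prod_{x\in V}\d s_x .
\end{equation}
We study~\eqref{gibbs} for spins $s_x$ in any of the following spaces $\Sigma$, with $\d s$ the uniform probability measure:
\begin{itemize}
\item attitudes: $\Sigma=SO_3(\R)$;
\item rods: $\Sigma=\{u\otimes u,\ u\in\mathbb S^2\}$, with $s\cdot s'=(u\cdot u')^2$;
\item unit vectors: $\Sigma=\mathbb S^{n-1}$, $n\geqslant2$.
\end{itemize}
In each case $\Sigma$ is a compact subset of a Euclidean space $\R^m$. We write $|\cdot|$ for the maximum norm in fixed orthonormal coordinates. Distances and diameters in $\R^m$ refer to this norm.

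\subsection{Networks with a three-dimensional skeleton}

The network $(V,J)$ may be random. We only ask that it contain a rough copy of a cube $\Lambda\subset\Z^3$. The points of $\Lambda$ are called sites, and two sites are adjacent if they are nearest neighbours.

\begin{definition}\label{def-skeleton}
Let $\beta>0$, $D\geqslant1$ and $\delta\in[0,1]$. A $(\beta,D,\delta)$-skeleton is a family of possibly random subsets $C_z\subset V$, $z\in\Lambda$, with the following properties. We call $z$ closed if $C_z$ is empty, and open otherwise.
\begin{itemize}
\item[(S1)] Each $C_z$ has at most $D$ elements and is connected by edges with $J_{xy}\geqslant\beta$.
\item[(S2)] If $z,z'$ are open and adjacent, then $C_z\cap C_{z'}\neq\emptyset$.
\item[(S3)] Each $x\in V$ belongs to at most $D$ of the sets $C_z$.
\item[(S4)] For every $S\subset\Lambda$, the probability that all sites of $S$ are closed is at most $\delta^{\#S}$.
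\end{itemize}
\end{definition}

The triple $(V,J,(C_z))$ is the \emph{environment}. Given the environment, the spins have law~\eqref{gibbs}, and $\P,\E$ refer to the joint law. For each open $z$ we fix a vertex $x_z\in C_z$ and a spanning tree of $C_z$ made of edges with $J_{xy}\geqslant\beta$, and we set $\sigma_z=s_{x_z}$.

Positive constants $c,C$ depend only on $\Sigma$, while $c_D,C_D$ may also depend on $D$. Their values can change from line to line.

\section{Link with plane rotators through quaternions}\label{sec-link}

\begin{definition}\label{def-chart}
A chart of $\Sigma$ is a parametrization $s=s(h,\varphi)$ by a height $h$ and a point $\varphi$ of a torus $(\R/2\pi\Z)^p$, with the following properties.
\begin{itemize}
\item Under $\d s$, the variable $\varphi$ is uniform and independent of $h$.
\item For a finite set of nonzero vectors $\chi\in\Z^p$ and functions $\kappa_\chi\geqslant0$,
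\[
s(h,\varphi)\cdot s(h',\varphi')=\kappa_0(h,h')+\sum_\chi\kappa_\chi(h,h')\cos\big(\chi\cdot(\varphi-\varphi')\big).
\]
\item For one distinguished vector $\chi_*$ we have $\kappa_{\chi_*}(h,h')\geqslant r(s)r(s')$, where $r:\Sigma\to[0,1]$ is continuous and depends only on the height.
\end{itemize}
We call $\theta=\chi_*\cdot\varphi$ the angle of the chart.
\end{definition}

\begin{proposition}\label{prop-charts}
For each of our spaces $\Sigma$ there are finitely many charts, say $N_c$, and a constant $c_0>0$ such that any two distinct points $s,s'\in\Sigma$ satisfy, in at least one of these charts,
\begin{equation}\label{separation}
r(s)\geqslant2c_0,\qquad r(s')\geqslant2c_0,\qquad 1-\cos(\theta-\theta')\geqslant c_0|s-s'|^2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Unit vectors.} For $i<j$ write $s_i+\mathrm is_j=re^{\mathrm i\theta}$, and let $h$ be the vector of the other coordinates. Then $s\cdot s'=h\cdot h'+rr'\cos(\theta-\theta')$, so this is a chart.

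Suppose that $s\cdot s'\geqslant-\frac12$, so that the Euclidean norm of $s\wedge s'$ satisfies $\|s\wedge s'\|\geqslant\frac12|s-s'|$. Choose $i<j$ with $|(s\wedge s')_{ij}|\geqslant\|s\wedge s'\|/n$. We have $s\wedge s'=\|s\wedge s'\|\,s\wedge u$ for a unit vector $u$, and $|(s\wedge u)_{ij}|\leqslant r$. Hence $r\geqslant1/n$, and likewise $r'\geqslant1/n$. Moreover $|\sin(\theta-\theta')|\geqslant|(s\wedge s')_{ij}|$, which gives~\eqref{separation}. If $s\cdot s'<-\frac12$, we use that the sum of $rr'\cos(\theta-\theta')$ over all $i<j$ is $(n-1)\,s\cdot s'$. One of the terms is at most $-1/n$, and~\eqref{separation} follows again.

\emph{Attitudes.} Write $A=R_3(\varphi_1)R_2(h)R_3(\varphi_2)$ in Euler angles, where $R_i$ denotes a rotation around $e_i$ and $h\in[0,\pi]$. The Haar measure is proportional to $\sin h\,\d h\,\d\varphi_1\d\varphi_2$. With $a=\cos\frac h2$ and $b=\sin\frac h2$, the matrix $A$ is represented by the unit quaternion
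\[
q=a\,e^{\mathbf k(\varphi_1+\varphi_2)/2}+b\,e^{\mathbf k(\varphi_1-\varphi_2)/2}\,\mathbf j ,
\]
and $A\cdot A'=2(q\cdot q')^2-\frac12$. Setting $\psi_i=\varphi_i-\varphi_i'$, we have $q\cdot q'=aa'\cos\frac{\psi_1+\psi_2}2+bb'\cos\frac{\psi_1-\psi_2}2$. Therefore
\begin{align*}
A\cdot A'={}&\kappa_0(h,h')+(aa')^2\cos(\psi_1+\psi_2)+(bb')^2\cos(\psi_1-\psi_2)\\
&+\tfrac12\sin h\sin h'\,(\cos\psi_1+\cos\psi_2).
\end{align*}
This is a chart with $\theta=\varphi_1$ and $r=\sin h/\sqrt2$. Note that $Ae_3=(\sin h\cos\theta,\sin h\sin\theta,\cos h)$. Multiplying on the left and on the right by cyclic permutation matrices, we get nine charts, whose angles are the azimuths of the columns of $A$ around the coordinate axes. We conclude by applying the case of $\mathbb S^2$ to the column in which $A$ and $A'$ differ most.

\emph{Rods.} Write $u=(\sin h\cos\varphi,\sin h\sin\varphi,\cos h)$ with $h\in[0,\frac\pi2]$. With $\psi=\varphi-\varphi'$,
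\[
(u\cdot u')^2=\kappa_0(h,h')+\tfrac12\sin2h\sin2h'\cos\psi+\tfrac12\sin^2h\sin^2h'\cos2\psi .
\]
We take $\theta=2\varphi$ and $r=\sin^2h/\sqrt2$, for each of the three choices of the polar axis. The norm $\|u\times u'\|$ is comparable to $|s-s'|$. Take as polar axis the direction of the largest coordinate of $u\times u'$. As above, $\sin h$ and $\sin h'$ are at least $1/\sqrt3$, and $|\sin\psi|\geqslant\|u\times u'\|/\sqrt3$. This gives~\eqref{separation}.
\end{proof}

Fix a chart, and let $\mathcal H$ be the $\sigma$-algebra generated by the environment and all the heights. Given $\mathcal H$, the variables $\varphi_x$ form a ferromagnetic system on a torus. In this system the coefficient of $\cos(\theta_x-\theta_y)$ is
\[
K_{xy}=J_{xy}\,\kappa_{\chi_*}(h_x,h_y)\geqslant J_{xy}\,r(s_x)r(s_y).
\]
This is the only property of~\eqref{gibbs} that we will use.

\section{Inequalities for plane rotators}\label{sec-rotators}

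For a finite family of integer vectors $\chi$ (repetitions are allowed), couplings $K_\chi\geqslant0$ and phases $g_\chi$, let
\[
Z(K,g)=\int\exp\Big(\sum_\chi K_\chi\cos(\chi\cdot\varphi-g_\chi)\Big)\d\varphi ,
\]
the integral being over a torus, and let $\langle\cdot\rangle_g$ be the corresponding average.

\begin{lemma}[\cite{MMP}]\label{lem-MMP}
For every integer vector $\chi_0$ and every phase $g_0$, we have $\langle\cos(\chi_0\cdot\varphi-g_0)\rangle_g\leqslant\langle\cos(\chi_0\cdot\varphi)\rangle_0$. Consequently $Z(K,g)/Z(K,0)$ is nonincreasing in each $K_\chi$.
\end{lemma}

\begin{proof}
Write the difference of the two averages as a double integral, over $\varphi$ (without phases) and $\varphi'$ (with phases). The substitution $\varphi=a-b$, $\varphi'=a+b$ preserves the Haar measure, and
\begin{align*}
\cos(\chi\cdot\varphi)+\cos(\chi\cdot\varphi'-g)&=2\cos(\chi\cdot a-\tfrac g2)\cos(\chi\cdot b-\tfrac g2),\\
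\cos(\chi\cdot\varphi)-\cos(\chi\cdot\varphi'-g)&=2\sin(\chi\cdot a-\tfrac g2)\sin(\chi\cdot b-\tfrac g2).
\end{align*}
After expanding the exponential, each term is a nonnegative multiple of $\iint F(a)F(b)\,\d a\,\d b$ with $F$ real, hence is nonnegative. The second assertion follows by differentiating $\log Z$.
\end{proof}

For a finite graph $H$ with two marked vertices $a,b$, let $\eta(H,\kappa)$ be the mean of $1-\cos(\psi_a-\psi_b)$ for the plane rotator measure, which is proportional to $\exp(\kappa\sum_{uv\in H}\cos(\psi_u-\psi_v))\,\d\psi$. The next proposition will play the role of the chessboard estimate.

\begin{proposition}\label{prop-decoupling}
Fix a chart and condition on $\mathcal H$. For $1\leqslant i\leqslant M$, let $H_i$ be a finite graph with marked vertices $a_i,b_i$, and let $\pi$ map the vertices of the disjoint union of the $H_i$ to $V$. Suppose that for all $x\neq y$, at most $K_{xy}/\kappa$ edges are mapped onto $\{x,y\}$. Then the variables $X_i=1-\cos(\theta_{\pi(a_i)}-\theta_{\pi(b_i)})$ satisfy
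\[
\E\Big[\exp\Big(\sum_iX_i\Big)\,\Big|\,\mathcal H\Big]\leqslant\exp\Big(5\sum_i\eta(H_i,\kappa)\Big).
\]
\end{proposition}

\begin{proof}
We build an enlarged ferromagnetic system. Give a new angle $\psi_u$ to each vertex $u$ of each $H_i$. For each edge $uv$, add the term $\kappa\cos(\psi_u-\psi_v)$ to the exponent and, if $\pi(u)\neq\pi(v)$, subtract $\kappa$ from $K_{\pi(u)\pi(v)}$. Finally add $t\sum_u\cos(\psi_u-\theta_{\pi(u)})$, with $t\geqslant0$. Let $Y_i=1-\cos(\psi_{a_i}-\psi_{b_i})$ and
\[
Q(t)=\frac{\langle\exp(\sum_iY_i)\rangle}{\langle\exp(-\sum_iY_i)\rangle}.
\]
Up to the factor $e^{2M}$, this is a ratio $Z(K,g)/Z(K,0)$, for the system with additional couplings equal to $1$ on the pairs $a_ib_i$, carrying the phase $\pi$ in the numerator. By Lemma~\ref{lem-MMP}, $Q$ is nonincreasing.

As $t\to\infty$, we get $\psi_u=\theta_{\pi(u)}$ and we recover the original conditional law. The denominator of $Q$ is at most $1$, so the left-hand side of the proposition is at most $Q(0)$. At $t=0$ the graphs $H_i$ are independent. Since $e^Y\leqslant1+4Y$ on $[0,2]$ and $\langle e^{-Y}\rangle\geqslant e^{-\langle Y\rangle}$, we get $Q(0)\leqslant\prod_ie^{5\eta(H_i,\kappa)}$.
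\end{proof}

To bound $\eta$ we use the argument of Garban and Spencer, which we reproduce. Let $\lambda$ be the mean of $\cos g$ for the density $p(g)$ proportional to $e^{\kappa\cos g}$ on the circle. We have $\lambda=1-\frac1{2\kappa}+O(\kappa^{-2})$, so $\lambda\geqslant e^{-1/\kappa}$ for large $\kappa$.

\begin{lemma}[\cite{GS}]\label{lem-GS}
Let $\gamma,\gamma'$ be two independent copies of a random simple path from $a$ to $b$ in $H$, and let $\#(\gamma\cap\gamma')$ be their number of common edges. Then
\[
\eta(H,\kappa)\leqslant2\big(\mathrm E\,\lambda^{-2\#(\gamma\cap\gamma')}-1\big).
\]
\end{lemma}

\begin{proof}
Take independent phases $g_{uv}=-g_{vu}$ of density $p$ on the edges, and write $p(g)$ for their joint density. Given $g$, sample $\psi$ with density $p(g-\nabla\psi)/Z(g)$, where $Z(g)=\int p(g-\nabla\psi)\,\d\psi$. By Lemma~\ref{lem-MMP}, $\eta(H,\kappa)$ is at most the mean of $1-\cos(\psi_b-\psi_a)$ in this model.

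Let $g'=g-\nabla\psi$. Since $Z(g')=Z(g)$, the pair $(g',\psi)$ has density $p(g'+\nabla\psi)p(g')/Z(g')$. Integrating in $\psi$, we see that $g'$ has the same law as $g$. Let $U(g)$ be the average over $\gamma$ of $\lambda^{-\#\gamma}\exp(\mathrm i\sum_{e\in\gamma}g_e)$. Then $\mathrm EU=1$ and $\mathrm E|U|^2\leqslant\mathrm E\lambda^{-2\#(\gamma\cap\gamma')}$. Moreover $U(g)=e^{\mathrm i(\psi_b-\psi_a)}U(g')$, so that
\[
|e^{\mathrm i(\psi_b-\psi_a)}-1|\leqslant|U(g')-1|+|U(g)-1| .
\]
Taking second moments gives the result.
\end{proof}

\section{Random paths in a cube with holes at all scales}\label{sec-paths}

Set $\ell=10^5m$, and assume until Theorem~\ref{thm-main} that the side of $\Lambda$ is a power of $\ell$. We partition $\Lambda$ into cubes of side $\ell^i$, called \emph{boxes of level $i$}. Boxes of level $0$ are sites. A box of level $i\geqslant1$ has $\ell^3$ \emph{children}, labelled by coordinates in $\{1,\dots,\ell\}^3$. Two boxes of the same level are adjacent if they share a face. The children of a box remain connected when any one of them is removed.

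A \emph{tree} in a box $E$ of level $j$ is obtained by choosing two distinct children of $E$, then two distinct children of each of them, and so on down to the sites. We label its $2^j$ leaves $T(w)$ by words $w\in\{0,1\}^j$, where the letter $w_i$ records the choice made in the box of level $i$. There are at most $\ell^{6\cdot2^j}$ trees in $E$.

\begin{definition}\label{def-clear}
Fix a chart. A site $z$ is clear if it is open and $r(s_x)\geqslant c_0$ for all $x\in C_z$. A box of positive level is clear if at most $2m+1$ of its children are not clear.

Let $B$ be a box of positive level. A site $z\in B$ is accessible in $B$ if it is clear, and if every box $E$ of positive level with $z\in E\subset B$ has at most one child which is not clear.
\end{definition}

These notions are $\mathcal H$-measurable. The following proposition is the only place where the dimension three is used.

\begin{proposition}\label{prop-paths}
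Let $B$ be a box of level $k\geqslant1$, and let $T,T'$ be trees in two boxes of level $j\leqslant k$ contained in $B$. Let $W$ be a set of words such that $T(w)$ and $T'(w)$ are accessible in $B$ for all $w\in W$. For each $w\in W$ there is a random connected set $S^w\subset B$ of clear sites, containing $T(w)$ and $T'(w)$, such that:
\begin{itemize}
\item[(a)] two independent copies $S,S'$ of $S^w$ satisfy $\mathrm E\,e^{t\,\#(S\cap S')}\leqslant e^{5\ell^3t}$ for $0\leqslant t\leqslant1/(36\ell)$;
\item[(b)] each site belongs to $S^w$ with positive probability for at most $8$ words $w$.
\end{itemize}
\end{proposition}

\begin{proof}
We complete the words by zeros to length $k$. A box is \emph{marked} if it contains a leaf of $T$ or $T'$, so a box has at most four marked children. In a clear box, a value of one of the three coordinates is \emph{free} if all the children with this value of this coordinate are clear and unmarked. At most $2m+5$ values of each coordinate are not free.

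A \emph{line of colour} $\omega\in\{0,1\}$ is a row of $\ell$ children whose two fixed coordinates are free and have parity $\omega$. Its children are clear and unmarked. No child lies on lines of both colours, since it has only three coordinates.

\emph{Construction.} Fix $w$, and call $T(w)$ and $T'(w)$ the endpoints. We define connected sets $S_i$ of clear boxes of level $i$, which include the boxes containing the endpoints, starting from $S_k=\{B\}$. Given $S_i$, we make the following independent uniform choices, among values of parity $w_i$. For each box of $S_i$ we choose a \emph{centre} $(o_1,o_2,o_3)$ with free coordinates. For each pair of adjacent boxes of $S_i$ we choose a \emph{port}: two coordinates along their common face, which are free in both boxes. Each coordinate is chosen among at least $\ell/4$ values.

If $E\in S_i$ contains an endpoint, we put all its clear children in $S_{i-1}$. Otherwise, for each port of $E$ we put three lines in $S_{i-1}$. For a port $(p_2,p_3)$ on a face normal to the first axis, these are
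\[
(*,p_2,p_3),\qquad(o_1,*,p_3),\qquad(o_1,o_2,*),
\]
and similarly for the other faces. In both cases the chosen children of $E$ are connected and include the child at each port. So $S_{i-1}$ is connected, and we take $S^w=S_0$.

\emph{Proof of (a).} Consider two copies, let $N_i=\#(S_i\cap S_i')$, and condition on the construction down to level $i$. Let $E\in S_i\cap S_i'$ contain no endpoint, and let $Y_E$ be the number of its children chosen in both copies. Each copy uses at most $18$ lines in $E$, and each line contains a given child with probability at most $16/\ell^2$. Hence
\[
Y_E\leqslant18\ell,\qquad\mathrm E\,Y_E\leqslant18\ell\cdot\frac{18\cdot16}{\ell^2}\leqslant\frac14 .
\]
For $t\leqslant1/(36\ell)$ this gives $\mathrm E\,e^{2tY_E}\leqslant1+4t\,\mathrm E\,Y_E\leqslant e^t$. The boxes split as on a chessboard into two classes, and within each class the $Y_E$ are independent. At most two boxes contain an endpoint. By the Cauchy--Schwarz inequality,
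\[
\mathrm E\,[e^{tN_{i-1}}\mid S_i,S_i']\leqslant e^{2\ell^3t}\,e^{tN_i/2}.
\]
Iterating up to $N_k=1$ proves (a).

\emph{Proof of (b).} For a box $E$ of level $i$, let $n(E)$ be the largest number of words of $W$ with the same first $i$ letters for which $E$ can belong to $S_i$. Thus $n(B)\leqslant1$. Let $E'$ be a child of $E$, fix the first $i-1$ letters, and count the words for which $E'$ can be chosen.

The leaves of one tree in $E$ are distinguished by their first $i$ letters. So at most four of these words have an endpoint in $E$, and none if $E$ is unmarked. For the other words, $E'$ lies on a line of colour $w_i$, which determines $w_i$. There are at most $n(E)$ of those, and none if $E'$ is marked. By descending induction, $n\leqslant4$ on marked boxes and $n\leqslant8$ on all boxes.
\end{proof}

\begin{proposition}\label{prop-pairs}
Fix a chart and $t_0>0$, and condition on $\mathcal H$. Consider disjoint boxes, and choose pairs of vertices in each of them as follows.
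\begin{itemize}
\item For an open site $z$, take one edge $xy$ of the spanning tree of $C_z$ with $r(s_x),r(s_y)\geqslant c_0$.
\item For a box of positive level, take the pairs $(x_{T(w)},x_{T'(w)})$, $w\in W$, with $T,T',W$ as in Proposition~\ref{prop-paths}.
\end{itemize}
Let $X_1,\dots,X_M$ be the values of $1-\cos(\theta_x-\theta_y)$ on all these pairs. If $\beta$ is large enough, then
\[
\E[X_i\mid\mathcal H]\leqslant C_D/\beta,\qquad\P(X_i\geqslant t_0\text{ for all }i\mid\mathcal H)\leqslant e^{-c_D\beta M}.
\]
The threshold on $\beta$ and the constant $c_D$ depend only on $\Sigma$, $D$ and $t_0$.
\end{proposition}

\begin{proof}
To a pair of the first kind we associate the graph with a single edge. For a pair of the second kind, we start from the sites which can belong to $S^w$. We join any two adjacent ones $z,z'$ by a separate path of at most $2D$ edges. We map this path to a walk from $x_z$ to $x_{z'}$, which follows the spanning tree of $C_z$ to a vertex of $C_z\cap C_{z'}$ and then the spanning tree of $C_{z'}$. (A walk of length zero is represented by one edge mapped to a point.)

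Choose a simple path between the endpoints in $S^w$. It gives a random simple path in this graph, and two copies have at most $2D\,\#(S\cap S')$ common edges. By Lemma~\ref{lem-GS} and (a), all our graphs satisfy $\eta(H,\kappa)\leqslant C_D/\kappa$ for $\kappa$ larger than a constant depending on $D$.

By (S3) and (b), at most $48D$ edges of these graphs are mapped onto a given edge $xy$. For such an edge, $K_{xy}\geqslant c_0^2\beta$. We can therefore apply Proposition~\ref{prop-decoupling} to $n$ copies of each graph, with $\kappa=c_0^2\beta/(48Dn)$. For all integers $1\leqslant n\leqslant c_D\beta$ we get
\[
\E\Big[\exp\Big(n\sum_iX_i\Big)\,\Big|\,\mathcal H\Big]\leqslant\exp(C_Dn^2M/\beta).
\]
With a single pair and $n=1$, Jensen's inequality gives the first bound. The second follows from Markov's inequality, with $n$ the integer part of a small multiple of $\beta$ such that $C_Dn/\beta\leqslant t_0/2$.
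\end{proof}

\section{Propagation of order from one scale to the next}\label{sec-scales}

We fix $\eps>0$, depending only on $\Sigma$, so small that with $R=3\ell^3\eps$ we have in every chart
\begin{equation}\label{eps}
|s-s'|\leqslant12R\quad\Longrightarrow\quad|r(s)-r(s')|\leqslant c_0 .
\end{equation}
We set $t_0=c_0(\eps/2D)^2$, and assume that $\beta$ is large enough for Proposition~\ref{prop-pairs}.

\subsection{Defects}

\begin{definition}\label{def-defect}
For a site $z$, let $\mathcal D(z)$ be the event that $z$ is closed, or that for some chart and some edge $xy$ of the spanning tree of $C_z$ we have $r(s_x),r(s_y)\geqslant c_0$ and $1-\cos(\theta_x-\theta_y)\geqslant t_0$.

Let $B$ be a box of positive level, and let $E,E'\subset B$ be boxes of the same level $j$. Then $\mathcal D(B;E,E')$ is the event that there exist trees $T$ in $E$ and $T'$ in $E'$, a chart, and at least $2^j/(4N_c)$ words $w$, such that $T(w),T'(w)$ are accessible in $B$ and the angles of $\sigma_{T(w)},\sigma_{T'(w)}$ satisfy $1-\cos(\theta-\theta')\geqslant t_0$. We write $\mathcal D(B)=\mathcal D(B;B,B)$.
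\end{definition}

\begin{proposition}\label{prop-defects}
Let $\alpha=\delta^{1/(N_c+1)}+C_De^{-c_D\beta}$, with suitable constants. For disjoint boxes $B_i$ of levels $k_i$, and for $B,E,E'$ as above,
\[
\P\Big(\bigcap_i\mathcal D(B_i)\Big)\leqslant\prod_i\alpha^{2^{k_i}},\qquad\P\big(\mathcal D(B;E,E')\big)\leqslant\alpha^{2^j}.
\]
\end{proposition}

\begin{proof}
We take a union bound over the data which realize the events. For a box of level $k\geqslant1$, these are two trees, a chart and a set of words, so there are at most $C^{2^k}$ choices. For a site, the datum is either ``closed'', or a chart and the index of an edge in the spanning tree.

For fixed data, let $M_0$ be the number of sites declared closed, and $M_a$ the total number of pairs assigned to the chart $a$. The corresponding event is the intersection of $N_c+1$ events. One has probability at most $\delta^{M_0}$ by (S4). The event for the chart $a$ has probability at most $e^{-c_D\beta M_a}$, by Proposition~\ref{prop-pairs} applied conditionally on the heights of this chart. The probability of the intersection is at most the geometric mean of these $N_c+1$ bounds. This mean is a product over the boxes, and summing over the data gives the first inequality. The second one is obtained in the same way.
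\end{proof}

\subsection{Regular boxes}

We now define the regular boxes by induction on the level, together with a rectangle $I(E)=\prod_{\mu=1}^m[l_\mu(E),u_\mu(E)]\subset\R^m$ which locates their spins. These notions do not refer to any chart.

\begin{definition}\label{def-regular}
A site $z$ is regular if it is open and $|s_x-\sigma_z|\leqslant\eps$ for all $x\in C_z$. We then set $I(z)=\{\sigma_z\}$.

A box $B$ of positive level is preregular if at most one of its children is not regular. In that case, $u_\mu(B)$ is the second largest of the numbers $u_\mu(E)$ and $l_\mu(B)$ is the second smallest of the numbers $l_\mu(E)$, where $E$ runs over the regular children and ties are counted with multiplicity. The box $B$ is regular if it is preregular and $I(B)$ has diameter at most $\eps$.
\end{definition}

A child $E$ of a preregular box $B$ is \emph{central} if it is regular and $I(E)\subset I(B)$. All but at most $2m+1$ children are central. In particular $I(B)$ is not empty, and $B$ contains a \emph{central tree}, obtained by always choosing central children. The spins $\sigma_z$ at its leaves belong to $I(B)$.

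\begin{lemma}\label{lem-diameter}
If $B$ is preregular, the union of $I(B)$ and of the sets $I(E)$, for $E$ a regular child of $B$, has diameter at most $R$.
\end{lemma}

\begin{proof}
Let $E,E'$ be adjacent regular boxes. If their level is positive, they have adjacent central children, since $\ell^2>2(2m+1)$. Repeating this, we reach adjacent regular sites $z,z'$ with $\sigma_z\in I(E)$ and $\sigma_{z'}\in I(E')$. By (S2), $|\sigma_z-\sigma_{z'}|\leqslant2\eps$.

The regular children of $B$ are connected, so the union of their rectangles has diameter at most $3\ell^3\eps=R$. The smallest rectangle containing this union has the same diameter, and it contains $I(B)$.
\end{proof}

Let $B$ be preregular. Let $v$ be the lower corner of $I(B)$, and for regular $E\subset B$ let $d(E)$ be the distance from $v$ to $I(E)$. We set $d(B)=0$. By Lemma~\ref{lem-diameter}, $d$ increases by at most $R$ from a box to a regular child. Along a central tree in a regular box $E$, it stays between $d(E)$ and $d(E)+\eps$.

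We say that a site $z\in B$ is \emph{anchored} if every box $E$ with $z\in E\subsetneq B$ is regular and satisfies $d(E)\leqslant5R$. The leaves of a central tree in $B$ are anchored, and their spins are within $R$ of $v$.

\begin{lemma}\label{lem-anchored}
Let $z,z'$ be anchored, with $\sigma_z\neq\sigma_{z'}$. There is a chart in which $z$ and $z'$ are accessible in $B$, and in which their angles satisfy $1-\cos(\theta-\theta')\geqslant c_0|\sigma_z-\sigma_{z'}|^2$.
\end{lemma}

\begin{proof}
Take the chart given by~\eqref{separation} for $\sigma_z$ and $\sigma_{z'}$. Since $|\sigma_z-v|\leqslant5R$, it follows from~\eqref{eps} that $r\geqslant c_0$ at all points of $\Sigma$ within $7R$ of $v$.

If $E$ is regular and $r\geqslant c_0$ at all points of $\Sigma$ within $\eps$ of $I(E)$, then $E$ is clear. This holds for sites by definition, and then for all boxes by induction, because central children inherit the hypothesis. Hence every regular box with $d(E)\leqslant6R$ is clear. This applies to all regular children of the boxes in $B$ containing $z$ or $z'$, which proves that these two sites are accessible.
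\end{proof}

The values of $d$ can drift by $R$ at each level, so a leaf of an arbitrary tree need not be anchored. We correct this by \emph{stopping} the tree. Given a tree $T$ in $B$, consider the boxes $E\subsetneq B$ of $T$ such that $d(E)>2R$ and all boxes $E'$ with $E\subset E'\subsetneq B$ are regular. In each maximal such box $E$, replace $T$ by a central tree of $E$. Call the result $\widehat T$. A maximal box has $d(E)\leqslant3R$, so we obtain the following two properties.
\begin{itemize}
\item A leaf which has been replaced is anchored, and its spin is at distance more than $2R$ from $v$.
\item A leaf which has not been replaced is anchored, provided all the boxes $E\subsetneq B$ containing it are regular.
\end{itemize}

\begin{proposition}\label{prop-regular}
If a box $B$ is not regular, then $\mathcal D(B)$ occurs or $B$ has two children which are not regular. Consequently, for a box of level $k$,
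\[
\P(B\text{ is not regular})\leqslant(4\ell^6\alpha)^{2^k}.
\]
\end{proposition}

\begin{proof}
If an open site is not regular, an edge of its spanning tree has $|s_x-s_y|>\eps/D$. Then $\mathcal D(z)$ occurs, by~\eqref{separation}.

Let $B$ be preregular but not regular, so that $u_\mu(B)-l_\mu(B)>\eps$ for some $\mu$. Every preregular box $E$ has two regular children whose value of $u_\mu$ is at least $u_\mu(E)$. Choosing them repeatedly, we get a tree $T^+$ of regular boxes, whose leaves have spins with $\mu$-th coordinate at least $u_\mu(B)$. In the same way we get a tree $T^-$, with this coordinate at most $l_\mu(B)$. Let $T^0$ be a central tree in $B$.

All the leaves of $\widehat T^+$, $\widehat T^-$ and $T^0$ are anchored. For each word $w$, the spin at one of the two sites $\widehat T^\pm(w)$ differs from the spin at $T^0(w)$ by more than $\eps/2$. Indeed, if one of these two leaves has been replaced, the difference exceeds $R$. Otherwise the spins at these two leaves differ from each other by more than $\eps$. The same sign works for at least half of the words. By Lemma~\ref{lem-anchored}, the same chart works for a fraction $1/N_c$ of those. So $\mathcal D(B)$ occurs.

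We now apply the alternative repeatedly. If $B$ is not regular, we obtain a finite binary family of nested boxes, whose terminal boxes $E$ are disjoint and all satisfy $\mathcal D(E)$. By Proposition~\ref{prop-defects} and a union bound over these families, the probability is at most $Q_k$, where
\[
Q_0=\alpha,\qquad Q_k=\alpha^{2^k}+\ell^6Q_{k-1}^2 .
\]
By induction, $Q_k\leqslant(4\ell^6\alpha)^{2^k}/(2\ell^6)$.
\end{proof}

\section{Long-range order}\label{sec-order}

\begin{theorem}\label{thm-main}
Let the spins be attitudes, rods or unit vectors. Suppose that the network has a $(\beta,D,\delta)$-skeleton indexed by a cube $\Lambda\subset\Z^3$ of any size. Then for all $z,z'\in\Lambda$,
\[
\E\Big[\max_{x\in C_z,\ y\in C_{z'}}|s_x-s_y|^2\Big]\leqslant\frac{C_D}\beta+C\delta^c,
\]
where the maximum is $0$ if $z$ or $z'$ is closed. The constants $c,C>0$ depend only on $\Sigma$, and $C_D$ only on $\Sigma$ and $D$.
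\end{theorem}

\begin{proof}
\emph{Reductions.} By repeated reflections, a cube whose side is a positive power of $\ell$ can be folded onto $\Lambda$, so that each site has at most $\ell^3$ preimages and adjacent sites have equal or adjacent images. This gives a $(\beta,\ell^3D,\delta^{1/\ell^3})$-skeleton. We may thus assume that $\Lambda$ is a box of positive level. We may also assume that $\beta$ is large and that $4\ell^6\alpha\leqslant\frac12$, since otherwise the bound is trivial for suitable constants.

When $\Lambda$ is regular, we define $v$ and $d$ with $B=\Lambda$. Let $E_j(z)$ be the box of level $j$ containing $z$. We set $\Delta(z)=\max_jd(E_j(z))$ if all these boxes are regular, and $\Delta(z)=\infty$ otherwise. By Proposition~\ref{prop-regular},
\begin{equation}\label{infinite}
\P(\Delta(z)=\infty)\leqslant C\alpha .
\end{equation}

\emph{Most sites stay close to $v$.} Suppose that more than a quarter of the sites satisfy $2R<\Delta<\infty$. Each leaf of a uniformly chosen tree in $\Lambda$ is a uniform site. So there is a tree $T$ for which a quarter of the leaves have this property. These leaves are all replaced in $\widehat T$. Comparing $\widehat T$ with a central tree and using Lemma~\ref{lem-anchored}, we see that $\mathcal D(\Lambda)$ occurs, which has probability at most $\alpha$. By~\eqref{infinite} and Markov's inequality, it follows that the event
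\[
G=\{\text{at least half of the sites satisfy }\Delta\leqslant2R\}
\]
has probability at least $1-C\alpha$.

\emph{A given site stays close to $v$.} Suppose that $3R<\Delta(z)<\infty$ and $\Delta(y)\leqslant2R$. Let $j$ be the largest level with $d(E_j(z))>3R$, so that $d(E_j(z))\leqslant4R$. Take central trees in $E_j(z)$ and $E_j(y)$. Their leaves are anchored in $\Lambda$, and the spins of the first tree differ from those of the second by at least $R-\eps\geqslant\eps$. By Lemma~\ref{lem-anchored}, the event $\mathcal D(\Lambda;E_j(z),E_j(y))$ occurs. On $G$, this applies to at least half of the sites $y$. Hence
\[
\P\big(G,\ 3R<\Delta(z)<\infty\big)\leqslant\frac2{\#\Lambda}\sum_{y\in\Lambda}\sum_j\P\big(\mathcal D(\Lambda;E_j(z),E_j(y))\big)\leqslant2\sum_{j\geqslant0}\alpha^{2^j}.
\]
Altogether, each site is anchored in $\Lambda$ with probability at least $1-C\alpha$.

\emph{Conclusion.} If $z$ and $z'$ are anchored, Lemma~\ref{lem-anchored} gives
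\[
|\sigma_z-\sigma_{z'}|^2\leqslant\frac1{c_0}\sum_{\text{charts}}\big(1-\cos(\theta-\theta')\big)\,\mathbf 1_{\{z,z'\text{ accessible in }\Lambda\}} .
\]
Each term has expectation at most $C_D/\beta$ by Proposition~\ref{prop-pairs}, with $z$ and $z'$ seen as trees in boxes of level $0$. In the same way,~\eqref{separation} and Proposition~\ref{prop-pairs} bound the expectation of $|s_x-s_y|^2$ by $C_D/\beta$ for each edge of the spanning trees of $C_z$ and $C_{z'}$. The left-hand side of the theorem is therefore at most $C_D/\beta+C\alpha$, which gives the result.
\end{proof}

We turn to the three applications. The fluid is defined as follows. Let $\nu:[0,\infty)\to[0,\infty)$ be bounded and measurable, with $\nu\geqslant1$ on $[0,8]$, for instance the indicator function of this interval. In the cube $[0,3n]^3$, the number $N$ of particles, their positions $X_i$ and their spins $s_i$ have a law proportional to
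\[
\frac{\zeta^N}{N!}\prod_{i<j}\mathbf 1_{\{\|X_i-X_j\|\geqslant1\}}\exp\big(\beta\,\nu(\|X_i-X_j\|)\,s_i\cdot s_j\big)\prod_i\d X_i\,\d s_i ,
\]
where $\zeta>0$ is the activity.

\begin{theorem}\label{thm-appl}
Let the spins be attitudes, rods or unit vectors.
\begin{itemize}
\item[(i)] \emph{Lattices.} Let $V$ contain a cube $\Lambda\subset\Z^3$. Let $J_{xy}\geqslant\beta$ for nearest neighbours in $\Lambda$, the other couplings being arbitrary nonnegative numbers. Then $\E|s_x-s_y|^2\leqslant C/\beta$ for all $x,y\in\Lambda$.
\item[(ii)] \emph{Percolation.} Consider bond percolation on $\Z^3$ with parameter $p>p_c$, and let $\mathcal C_\infty$ be its infinite cluster. In $V=[-L,L]^3\cap\Z^3$, let $J=\beta$ on open edges and $J=0$ otherwise. For every $\eta>0$ there is $\beta_0$ such that, for all $\beta\geqslant\beta_0$ and all $x,y\in\Z^3$,
\[
\limsup_{L\to\infty}\ \E\big[|s_x-s_y|^2\,\mathbf 1_{\{x,y\in\mathcal C_\infty\}}\big]\leqslant\eta .
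\]
\item[(iii)] \emph{Fluids.} For every $n\geqslant1$, we have $\P(N<n^3/2)\leqslant2/\zeta$ and
\[
\E\Big[\frac{\mathbf 1_{\{N\geqslant1\}}}{N^2}\sum_{i,j}|s_i-s_j|^2\Big]\leqslant\frac C\beta+\frac C{\zeta^c}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
(i) Let $C_z$ consist of $z$ and its neighbours in $\Lambda$. This is a $(\beta,7,0)$-skeleton.

(ii) We use the following standard fact~\cite{Pi}, \cite[Section 7.4]{Gr}. For $p>p_c$, with probability $1-\delta_n\to1$, the percolation restricted to $[-n,n]^3$ has a cluster joining each pair of opposite faces, and no other cluster of diameter at least $n/2$.

When this happens in $nz+[-n,n]^3$, let $C_z$ be this cluster, and otherwise let $C_z=\emptyset$. The cubes of two adjacent sites overlap in a slab of width $n$, which gives (S2). The states of sites at mutual distances at least $3$ in the maximum norm are independent, which gives (S4) with $\delta=\delta_n^{1/27}$. Conditions (S1) and (S3) hold with $D=(2n+1)^3$. If $x\in\mathcal C_\infty$ is within $n/2$ of $nz$ in the maximum norm and $z$ is open, then $x\in C_z$. By Theorem~\ref{thm-main}, the upper limit is at most $C_D/\beta+C\delta_n^{c}$. We choose $n$ first, and then $\beta_0$.

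(iii) Given the positions, the spins have law~\eqref{gibbs}. Divide the cube into $n^3$ cells of side $3$, each of which contains at most $125$ particles. If the cell $z$ is not empty, let $C_z$ be the set of the particles in this cell and in the adjacent ones. Since $3\sqrt6<8$, conditions (S1)--(S3) hold with $D=875$.

We have $\int s\cdot s'\,\d s\geqslant0$ for all $s'$. By Jensen's inequality, adding a particle never decreases the partition function of the spins. A particle placed in the central unit cube of an empty cell always satisfies the hard core constraint. So, given the positions outside a cell, this cell is empty with probability at most $1/(1+\zeta)$. This proves (S4) with $\delta=1/\zeta$ when $\zeta\geqslant1$ (the statement is trivial otherwise). It also gives the bound on $N$, by Markov's inequality. Summing Theorem~\ref{thm-main} over all pairs of cells, we get $\E\sum_{i,j}|s_i-s_j|^2\leqslant n^6(C/\beta+C\zeta^{-c})$, and the result follows.
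\end{proof}

We end with a few remarks. For attitudes, $\frac1{2N^2}\sum_{i,j}\|A_i-A_j\|^2=\frac32-\|\frac1N\sum_iA_i\|^2$. So (iii) says that the order parameter used in~\cite{F} is close to $1$, uniformly in the volume, for an interaction of finite range. For rods, it gives nematic long-range order in a continuum fluid with freely rotating molecules. In (ii), the probability that $x,y\in\mathcal C_\infty$ is bounded below uniformly in $x,y$, by the Harris inequality, so the statement is indeed one of long-range order. In (i), the order $1/\beta$ is that of the fluctuations of a single spin in the field of its neighbours. Since additional couplings are arbitrary, (i) extends to cubes of $\Z^d$ for all $d\geqslant3$, by joining two points through at most $d$ three-dimensional cubes.

Several questions remain open. Our proof needs the charts of Definition~\ref{def-chart}, and we do not know of any for $SO_n(\R)$ with $n$ large. It needs strong individual couplings, so it does not reach the regime of many weak interactions near the mean-field thresholds of~\cite{F}, and it says nothing about the order of the transition. Finally, it concerns equilibrium states. Long-range order for self-propelled bodies, whose invariant measure is not of the form~\eqref{gibbs}, is not addressed here.

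\begin{thebibliography}{99}
\bibitem{AMMSS} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly, N. Srivastava, Group synchronization on grids, \emph{Math. Stat. Learn.} 1 (2018).
\bibitem{AZ} N. Angelescu, V. A. Zagrebnov, A lattice model of liquid crystals with matrix order parameter, \emph{J. Phys. A} 15 (1982).
\bibitem{AGS} J. Aru, C. Garban, A. Sep\'ulveda, Percolation for 2D classical Heisenberg model and exit sets of vector valued GFF, arXiv:2212.06767.
\bibitem{B1} T. Balaban, A low temperature expansion for classical $N$-vector models I, \emph{Comm. Math. Phys.} 167 (1995).
\bibitem{B2} T. Balaban, The large field renormalization operation for classical $N$-vector models, \emph{Comm. Math. Phys.} 198 (1998).
\bibitem{BPP} I. Benjamini, R. Pemantle, Y. Peres, Unpredictable paths and percolation, \emph{Ann. Probab.} 26 (1998).
\bibitem{BC} M. Biskup, L. Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, \emph{Comm. Math. Phys.} 238 (2003).
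\bibitem{DG} P. Dario, C. Garban, Phase transitions for the XY model in non-uniformly elliptic and Poisson--Voronoi environments, arXiv:2311.16546.
\bibitem{DDFM} P. Degond, A. Diez, A. Frouvelle, S. Merino-Aceituno, Phase transitions and macroscopic limits in a BGK model of body-attitude coordination, \emph{J. Nonlinear Sci.} 30 (2020).
\bibitem{DFM} P. Degond, A. Frouvelle, S. Merino-Aceituno, A new flocking model through body attitude coordination, \emph{Math. Models Methods Appl. Sci.} 27 (2017).
\bibitem{DiG} M. Disertori, A. Giuliani, The nematic phase of a system of long hard rods, arXiv:1112.5564.
\bibitem{Du} F. Dunlop, Correlation inequalities for multicomponent rotators, \emph{Comm. Math. Phys.} 49 (1976).
\bibitem{EG} C. Erignoux, A. Giuliani, Nematic first order phase transition for liquid crystals in the van der Waals--Kac limit, arXiv:2002.12875.
\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
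\bibitem{FS} J. Fr\"ohlich, T. Spencer, Massless phases and symmetry restoration in abelian gauge theories and spin systems, \emph{Comm. Math. Phys.} 83 (1982).
\bibitem{F} A. Frouvelle, Body-attitude alignment: first order phase transition, link with rodlike polymers through quaternions, and stability, arXiv:2011.14891.
\bibitem{GS} C. Garban, T. Spencer, Continuous symmetry breaking along the Nishimori line, \emph{J. Math. Phys.} 63 (2022).
\bibitem{G} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970).
\bibitem{Gr} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.
\bibitem{He} Q. He, Nematic order in monomer-dimer models of Heilmann and Lieb with lateral attraction in dimensions $d\geqslant2$, arXiv:2610.08600.
\bibitem{KK} T. Kennedy, C. King, Spontaneous symmetry breakdown in the abelian Higgs model, \emph{Comm. Math. Phys.} 104 (1986).
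\bibitem{MMP} A. Messager, S. Miracle-Sol\'e, C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, \emph{Comm. Math. Phys.} 58 (1978).
\bibitem{PS} A. Patrascioiu, E. Seiler, Percolation and the existence of a soft phase in the classical Heisenberg model, \emph{J. Stat. Phys.} 106 (2002).
\bibitem{Pi} A. Pisztora, Surface order large deviations for Ising, Potts and percolation models, \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{Sz} A.-S. Sznitman, Decoupling inequalities and interlacement percolation on $G\times\Z$, \emph{Invent. Math.} 187 (2012).
\end{thebibliography}

\end{document}
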